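\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\title[The equivariant GW/DT correspondence]{The Gromov-Witten/Donaldson-Thomas Correspondence for Threefolds with a Torus Action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ch}{\mathsf{ch}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Tot}{\operatorname{Tot}}

\begin{document}

\begin{abstract}
We prove the equivariant GW/DT correspondence, in all curve classes and to all orders, for every smooth projective threefold on which a torus acts nontrivially. The result extends to stable pairs and to arbitrary descendent insertions.
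\end{abstract}
\maketitle

\section{Introduction}

Curves in a threefold can be counted as stable maps or as subschemes. Maulik, Nekrasov, Okounkov and Pandharipande conjectured that the two counts agree \cite{MNOP}, and Bryan and Pandharipande formulated the conjecture for equivariant invariants \cite{BP}. Gholampour and Song \cite{GS} tested it on the bundles $\PP(\OO\oplus L_1\oplus L_2)$ over a curve. For $\deg L_i\le0$ they verified its leading term in two curve classes. We prove the whole conjecture for these bundles, and for every other projective threefold on which the torus acts nontrivially.

Let $X$ be a smooth connected complex projective threefold with an action of a torus $T$. Let $\beta\in H_2(X,\mathbf Z)$, put $d_\beta=-K_X\cdot\beta$, and let $\gamma_1,\dots,\gamma_r\in H_T^*(X)$. The Gromov-Witten partition function is
\[
\mathsf Z^{GW}_\beta(\gamma_1,\dots,\gamma_r)=\sum_{h\in\mathbf Z}u^{2h-2+d_\beta}\int_{[\overline M^\bullet_{h,r}(X,\beta)]^{vir}}\prod_a\operatorname{ev}_a^*\gamma_a .
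\]
The domains may be disconnected, but no connected component is contracted. All integrals take values in $H_T^*(\mathrm{pt})$.

Let $I_n(X,\beta)$ be the Hilbert scheme of curves of class $\beta$ and Euler characteristic $n$, and let $\mathbb F$ be the structure sheaf of its universal subscheme. Write $\tau_k(\gamma)$ for the integral of $\gamma\cdot\operatorname{ch}_{k+2}(\mathbb F)$ along $X$. The reduced Donaldson-Thomas partition function is
\[
\mathsf Z^{DT}_\beta(\gamma_1,\dots,\gamma_r)'=M(-q)^{-\int_Xc_3(T_X\otimes K_X)}\sum_{n\in\mathbf Z}q^n\int_{[I_n(X,\beta)]^{vir}}\prod_a\tau_0(\gamma_a),
\]
where $M(q)=\prod_{n\ge1}(1-q^n)^{-n}$. The prefactor is the inverse of the series for $\beta=0$ \cite{Li2,LP}.

\subsection*{GW/DT Conjecture.} The reduced Donaldson-Thomas partition function is a rational function of $q$, and the substitution $(-q)^{1/2}=e^{iu/2}$ gives
\[
(-i)^{d_\beta}\,\mathsf Z^{GW}_\beta(\gamma_1,\dots,\gamma_r)=(-q)^{-d_\beta/2}\,\mathsf Z^{DT}_\beta(\gamma_1,\dots,\gamma_r)'.
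\]

\begin{thm}\label{main}
If $T$ acts nontrivially on $X$, then the GW/DT Conjecture holds for all $\beta$ and all $\gamma_1,\dots,\gamma_r$. It also holds for the trivial action if $X$ is birational to $S\times\PP^1$ for some surface $S$.
\end{thm}

This is the primary case of Theorem \ref{desc}. For the same threefolds, that theorem also proves the equivariant descendent correspondence of Pandharipande and Pixton between Gromov-Witten theory and the theory of stable pairs (PT) \cite{PT}.

The equivariant conjecture was known for local curves \cite{BP,OP}, for toric threefolds \cite{MOOP}, and recently for toric pairs \cite{MR}. For stable pairs, Pandharipande and Pixton treated descendents on toric threefolds \cite{PP1} and on certain projective bundles and complete intersections \cite{PP2}. Pardon \cite{Pa} proved the primary GW/PT correspondence, also in families, when $-K_X$ is nef. We use the theorems of \cite{PP1,MR,Pa}, but we assume neither toric geometry nor positivity. The projective case that we do not settle is the trivial action on a threefold which is not ruled, where the statement is the non-equivariant conjecture of \cite{MNOP}. We do not treat the relative conjectures.

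In Section 2 we show that certain relative Gromov-Witten invariants detect all relative conditions (Proposition \ref{caps}). In Section 3 we compare ideal sheaves with stable pairs in two basic cases (Propositions \ref{psi} and \ref{wall}). In Section 4 we turn the degeneration formula into a rule for transferring the correspondence from one threefold to another. This gives birational invariance in Section 5, and the case $S\times\PP^1$ in Section 6. Theorem \ref{main} follows from these two results.

\subsection*{Notation.} Cohomology has complex coefficients, and $\kk$ is the fraction field of $H_T^*(\mathrm{pt})$. A \emph{local surface} is the total space of a line bundle on a smooth projective surface, with $T=\CC^*$ scaling the fibres with weight $t$. Its invariants are defined by virtual localization \cite{GP}.

We also use smooth families of projective threefolds or local surfaces over a smooth connected projective base $B$ with trivial action. Curves then lie in the fibres, and $\beta$ is a class in the total space. Chern classes and diagonals are relative to $B$, and invariants lie in $H^*(B)\otimes\kk$. Every DT series is reduced, that is, divided by the series for $\beta=0$ without insertions.

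\section{The Gromov-Witten Theory of Three Caps}

Let $D$ be a smooth invariant divisor in a threefold $R$. The relative conditions along $D$ span the free supercommutative $\kk((u))$-algebra $\FF^{GW}=\bigoplus_d\FF^{GW}_d$ on symbols $(m,\alpha)$. Here $m\ge1$ is a contact order, $\alpha$ runs through a basis of $H_T^*(D)\otimes\kk$, and $d$ is the total contact order. Relative invariants of $(R,D)$, summed over the genus $h$ with weight $u^{2h-2}$, are linear functionals on $\FF^{GW}$. On stable maps we write $\tau_k(\gamma)=\psi^k\operatorname{ev}^*\gamma$. We need three collections of functionals.

\begin{enumerate}
\item[(A)] Let $N$ be an equivariant bundle of rank $c\geq1$ on a smooth projective $Z$ of dimension $3-c$. Let $R=\PP(N\oplus\OO)$ and $D=\PP(N)$, and let $\iota:Z\to R$ be the zero section. Insert any monomial in the $\tau_k(\iota_*\delta)$, where $\delta\in H_T^*(Z)$, and sum over the curve classes contracted in $Z$.

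\item[(B)] Let $R$ be a local surface over a $\PP^1$-bundle with two disjoint sections over a curve $Z$. Let $D$ be the preimage of one section and let $\iota:Z\to R$ be the other. Define the functionals as in (A).

\item[(C)] Blow up the origin in $\PP^2$. Let $E'$ be the exceptional curve, $E$ the line at infinity, and $f$ the class of the ruling. Then blow up, one after another, $d$ moving points $e_1,\dots,e_d$ on the strict transform of $E'$. This gives a family of surfaces $\Sigma_d\to(E')^d$. Let $E_i$ be the total transform of the exceptional curve over $e_i$. Put $R=\Tot K_{\Sigma_d/\PP^2}$ and $D=E\times\CC$. Take the invariant without insertions in a class $df-\sum\nu_iE_i$ with $\sum\nu_i=d$, and integrate it against any class in $H^*((E')^d)$.
\end{enumerate}

\begin{prop}\label{caps}
In cases (A) and (B) the functionals have no common kernel on $\FF^{GW}$. In case (C) they have no common kernel on $\FF^{GW}_d$.
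\end{prop}

\textsc{Proof:} We collect the functionals in a generating series $b$. In (A) and (B) we insert $\exp(\sum x_{k,\delta}\tau_k(\iota_*\delta))$, with $\delta$ running through a basis. In (C) we weight a class by $\prod x_i^{\nu_i}$ and keep the value in $H^*((E')^d)$.

In (C), every connected component of a curve lies in a fibre of the ruling. It therefore meets the strict transform of $E'$ nonnegatively. The total intersection number is zero, so each component has a class $mf-\sum\nu_iE_i$ with $\sum\nu_i=m$. The weights are monomials in $x_1,x_2/x_1,\dots,x_d/x_{d-1}$.

Disconnected invariants are products of connected ones. In all three cases this gives
\[
b\Big(\prod_{i}u^2\cdot(m_i,\alpha_i)\Big)=U\cdot\Big(\prod_i\phi_{m_i,\alpha_i}+O(u)\Big).
\]
Here $U$ is the invertible contribution of the components without contact points, and $\phi_{m,\alpha}$ is the connected genus zero series with the single contact $(m,\alpha)$. The lowest power of $u$ in a nonzero element of $\ker b$ thus gives a polynomial relation over $\kk$ among the $\phi_{m,\alpha}$. We show that there is no such relation, of degree at most $d$ in case (C).

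In (A) and (B) it suffices to show that the terms of the $\phi_{m,\alpha}$ linear in $x$ are linearly independent. Indeed, after subtracting the constant terms, the lowest part of a relation is a relation among the linear terms.

(A) Let $h$ be the hyperplane class of $\PP(N)$, and take $\alpha=\delta'h^j$ with $0\le j<c$. The coefficient of $x_{k,\delta}$ in $\phi_{m,\alpha}$ is $\int_Z\delta\delta'\theta_{k,m,j}$, where $\theta_{k,m,j}$ is obtained by integrating over the maps to the fibres. A dimension count gives
\[
\theta_{k,m,j}\in H_T^{2(k-(cm-1-j))}(Z).
\]
So $\theta_{k,m,j}=0$ for $k<cm-1-j$. For $k=cm-1-j$ it is the invariant $m^j/(m!)^c$ of $(\PP^c,\PP^{c-1})$ computed in \cite[Section 7]{HLR}. The numbers $cm-1-j$ run through the nonnegative integers exactly once. Independence follows from triangularity and Poincar\'e duality on $Z$.

(B) The coefficient is $\int_Z\delta\delta'\theta_{k,m}$ with $\theta_{k,m}\in H^*(Z)\otimes\kk$. The integrand is that of the case $c=1$, multiplied by an inverse Euler class whose leading term is a power of $t$. Hence the $H^0(Z)$ component of $\theta_{k,m}$ vanishes for $k>m-1$, and for $k=m-1$ it is a power of $t$ divided by $m!$. So the matrix $(\theta_{k,m})_{k<n,\,m\le n}$ is invertible for every $n$.

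(C) Let $h$ be the point class of $E\cong E'$, and let $h_i$ be its pullback from the $i$th factor of $(E')^d$. We claim that
\[
\phi_{m,1}\equiv\lambda_m\sum_ix_i^m \pmod{H^{\ge2}},\qquad \phi_{m,h}\equiv\lambda_m\sum_ix_i^mh_i\pmod{H^{\ge4}},
\]
where $\lambda_m=(-1)^{m-1}m^{-2}t^{-2m-1}$.

The genus zero moduli spaces of $(\Sigma_d,E)$ in question have relative virtual dimension zero. Only the leading term $t^{-2m-1}$ of the inverse Euler class therefore matters. When the $e_i$ are distinct, the only maps are the $m$-fold covers of the $(-1)$-curves $f-E_i$. Each such curve contributes $(-1)^{m-1}/m^2$ by \cite[Proposition 5.2]{GPS}, which gives the first formula. If we fix the contact point $e\in E$, we obtain a divisor on $(E')^d$ supported on $\bigcup_i\{e_i=e\}$. Its multiplicities can be read off where the $e_i$ are distinct, which gives the second formula.

The monomials with at most $d$ factors in the sums $\sum_i x_i^m$ and $\sum_i x_i^mh_i$ are linearly independent, as one sees from their terms with the largest number of distinct indices. Given a relation of degree at most $d$, take its part with the fewest factors $\phi_{m,h}$ and its component of lowest cohomological degree. This contradicts the independence. \qed

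\section{The Donaldson-Thomas Theory of Two Basic Cases}

Let
\[
\mathbb D=\CC((q))[c_1,c_2,c_3,\ch_2,\ch_3,\dots],
\]
graded by the subscripts. For $\Theta\in\mathbb D$, let $\Theta(\gamma)$ be the integral of $\gamma\cdot\Theta$ along $X$, where $c_i=c_i(T_X)$ and $\ch_k=\operatorname{ch}_k(\mathbb F)$. This makes sense for stable pairs as well. For a set $I$ of indices we write $k_I=(k_a)_{a\in I}$ and $\gamma_I=\prod_{a\in I}\gamma_a$. The results of this section are the following.

\begin{prop}\label{psi}
There are elements $\Psi_{k_1,\dots,k_r}\in\mathbb D$, symmetric in the indices, with the following property. On every smooth quasi-projective toric threefold, the equivariant PT series with insertion $\prod_a\tau_{k_a}(\gamma_a)$ equals the equivariant DT series with insertion
\begin{equation}\label{rule}
\sum_{\pi}\prod_{I\in\pi}\Psi_{k_I}(\gamma_I),
\end{equation}
where $\pi$ runs through the set partitions of $\{1,\dots,r\}$. The equality holds for the contribution of each invariant $1$-cycle. If all $k_a$ are zero, then \eqref{rule} is $\prod_a\tau_0(\gamma_a)$.
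\end{prop}

\begin{prop}\label{wall}
Let $\mathcal S\to B$ be a smooth family of projective surfaces, and let $X=\Tot K_{\mathcal S/B}$. Then the DT and PT series of $X$ without insertions are equal in $H^*(B)\otimes\kk((q))$.
\end{prop}

We begin with a nonvanishing statement. Let $Y=\PP^2\times\PP^1$ and $Y_\infty=\PP^2\times\infty$, and let $p\in\PP^2\times0$ be a torus fixed point.

\begin{lem}\label{faith}
Let $0\neq\Theta\in\CC((q))[\ch_2,\ch_3,\dots]$. For $d\gg0$, the non-equivariant DT and PT series of $(Y,Y_\infty)$ in class $d[\PP^1]$ with insertion $\Theta(p)$ are nonzero elements of $H^*(\Hilb^d\PP^2)((q))$.
\end{lem}

\textsc{Proof:} In both theories the moduli space of least Euler characteristic is $\Hilb^d\PP^2$, with its fundamental class. So it suffices to show that the classes $\ch_k(p)$ on $\Hilb^d\PP^2$ satisfy no relation of a given degree when $d$ is large.

Let $h$ be the hyperplane class. The classes $\ch_{m+1}(h^j)$, for $m\geq1$ and $0\le j\le2$, have degree $m-1+j$ and generate the cohomology ring \cite{ES}. G\"ottsche's formula \cite{Go} reads
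\begin{equation}\label{gott}
\sum_{d,i}\dim H^{2i}(\Hilb^d\PP^2)\,z^iy^d=\prod_{m\ge1}\prod_{j=0}^2(1-z^{m-1+j}y^m)^{-1}.
\end{equation}
As $d\to\infty$, the Betti numbers become those of the polynomial ring on the generators of positive degree. \qed

\medskip
\textsc{Proof of Proposition \ref{psi}:} Let $GL_3$ act on $(\PP^3,\PP^2)$, fixing the origin $0$. Put
\[
\mathcal H=\bigoplus_dH^*_{GL_3}(\Hilb^d\PP^2)\otimes\CC((q)),
\]
with $H^{2i}$ of the $d$th summand placed in degree $i+2d$. Send $\Theta$ to the relative series with insertion $\Theta(0)$, summed over $d$. Since the virtual dimension is $4d$, this defines graded maps $b^{DT},b^{PT}:\mathbb D\to\mathcal H$ of free $\CC((q))[c_1,c_2,c_3]$-modules.

Both maps are injective modulo $(c_1,c_2,c_3)$. Otherwise, degeneration of $Y$ to the normal cone of $p$ would contradict Lemma \ref{faith}. Setting $y=z^2$ in \eqref{gott} shows that source and target both have graded rank $\prod_{k\ge2}(1-z^k)^{-1}$. So both maps are isomorphisms. Put $\Phi=(b^{DT})^{-1}b^{PT}$.

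By \cite[Theorem C]{MR}, the equivariant DT and PT series of a projective toric pair agree, for all primary insertions and relative conditions. Applied to $(\PP^3,\PP^2)$, this gives $\Phi(\ch_2^r)=\ch_2^r$.

Now let $X$ be projective and toric, possibly relative to a smooth toric divisor. Degenerate it to the normal cones of the fixed points $x$ off that divisor, and apply the same theorem to the blow-up. By the degeneration formula \cite{LW},
\begin{equation}\label{points}
\text{PT with }\prod_x\Theta_x(x)\quad\text{equals}\quad\text{DT with }\prod_x(\Phi\Theta_x)(x).
\end{equation}
We may add primary insertions to both sides, since their pullbacks contribute only on the blow-up. Each primary insertion restricts to a scalar over an invariant cycle, and these scalars distinguish the finitely many invariant cycles of class $\beta$. Hence \eqref{points} holds cycle by cycle. It then holds for an open toric subvariety as well, because the extra fixed points contribute a factor which the reduction removes.

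Define $\Phi^\circ_{k_1,\dots,k_r}$ recursively by
\[
\Phi(\ch_{k_1+2}\cdots\ch_{k_r+2})=\sum_\pi\prod_{I\in\pi}\Phi^\circ_{k_I},
\]
and put $\Psi_{k_I}=\Phi^\circ_{k_I}/c_3^{|I|-1}$. If the $\gamma_a$ are classes of fixed points, the asserted equality is \eqref{points}. It follows for all $\gamma_a$ by linearity. The last assertion follows from $\Phi(\ch_2^r)=\ch_2^r$.

It remains to show that $\Psi_{k_1,\dots,k_r}$ lies in $\mathbb D$. We use induction on $r$. Apply the equality to $(Y,Y_\infty)$, with $\gamma_1=[p]$ and $\gamma_a=[\PP^2\times0]$ for $a>1$. Let $s_1,s_2,s_3$ be the weights at $p$, with $s_3$ along $\PP^1$. The PT series is polynomial in the $s_i$. By induction, so are the terms of \eqref{rule} with more than one block. The remaining term is $\Phi^\circ_{k_1,\dots,k_r}(p)/(s_1s_2)^{r-1}$.

Write $\Phi^\circ_{k_1,\dots,k_r}=s_1^e\Theta$ with $\Theta|_{s_1=0}\ne0$. Apply Lemma \ref{faith} to the coefficients of lowest order in $s_2,s_3$ of $\Theta|_{s_1=0}$. It shows that some DT series with insertion $\Theta(p)$ is not divisible by $s_1$. Thus $e\ge r-1$. By symmetry, $c_3^{r-1}$ divides $\Phi^\circ_{k_1,\dots,k_r}$. \qed

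\medskip
For Proposition \ref{wall} we adapt the wall-crossing of Kuhn, Liu and Thimm \cite{KLT} to families. Fix $\beta\ne0$ and an upper bound for the Euler characteristic. Consider pairs $(F,s)$ on the fibres of $X\to B$, where $F$ is a sheaf with proper support of class $\beta$, and $s$ is a section whose cokernel has finite length. Choose a line bundle $A$ on $\mathcal S$ so ample that every $F\otimes A$ is globally generated and has no higher cohomology. Let $\mathfrak M_n$ be the stack of pairs for which $V=V(F)=H^0(F\otimes A)$ has dimension $n$.

On a smooth projective variety of any dimension, such pairs form a GIT semistable locus. The points of its quotient are Cohen-Macaulay curves together with $0$-cycles \cite[Section 3]{ST}. We apply this to $\overline X=\PP(K_{\mathcal S/B}\oplus\OO)$. Lying in a fibre is a closed condition, and lying in $X$ is a saturated open condition. So $\mathfrak M_n$ has a quasi-projective good quotient $\mathsf M_n$, and $\mathsf M_n^T$ is proper. Let $\kappa=\det T_{X/B}$, a trivial line bundle of weight $t$.

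\begin{lem}\label{vir}
Let $M$ be a quasi-projective scheme with a linearized action of $T\times\CC^*$. Let $g:M\to\mathfrak M_n$ be smooth and equivariant, with $\CC^*$ acting trivially on $\mathfrak M_n$. Then $M$ has an equivariant virtual class with relative tangent class
\[
\mathbb T=\chi(\OO,F)+\chi(F,\OO)-\chi(F,F)+T_g-\kappa\otimes T_g^\vee .
\]
It depends only on $M\to B$ and $\mathbb T$, and satisfies the virtual localization formula.
\end{lem}

\textsc{Proof:} We first check that deforming $(F,s)$ is the same as deforming $I=[\OO_{\overline X}\to F]$ with trivialized determinant. Let $I'$ be such a deformation over an Artin ring, and let $C$ be the support of $F$. Off $C$ the determinant gives an isomorphism $I'\to\OO$.

We have $\mathcal H^i_C(I^\vee)=0$ for $i\le0$, and $\mathcal H_C^1(I^\vee)$ embeds in the pure sheaf $\mathcal Ext^2(F,\OO)$. By induction on the length of the ring, the map $I'\to\OO$ extends uniquely across $C$ once it extends at the generic points of the curves in $C$. There it extends by the Hilbert-Burch theorem. Its cone is a flat deformation of $F$, as required.

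So $\mathfrak M_n\to B$ has an obstruction theory $\mathbb E$ with $\mathbb E^\vee=R\mathrm{Hom}(I,I)_0[1]$ \cite{STV}. It has amplitude $[-2,1]$, and Serre duality gives $\mathbb E^\vee\cong\kappa\otimes\mathbb E[-1]$. Since $M$ is a scheme, $T_g^\vee$ surjects onto $h^1(g^*\mathbb E)$. Hence $\kappa\otimes T_g^\vee$ surjects onto $h^2(g^*\mathbb E^\vee)$.

By Jouanolou's trick there is an equivariant torsor $\widetilde M\to M$ under a vector bundle, with $\widetilde M$ affine. On $\widetilde M$, an equivariant map from a vector bundle to the top cohomology of a complex lifts to the complex. Therefore $\Omega_{\widetilde M/\mathfrak M_n}[-1]\to\mathbb L_{\mathfrak M_n/B}$ lifts to $\mathbb E$. The cone $\mathbb E'$ of the lift is an obstruction theory for $\widetilde M\to B$, of amplitude $[-2,0]$.

In the same way, the surjection above lifts to $\kappa\otimes T_g^\vee[-2]\to(\mathbb E')^\vee$. The dual of its cone is a perfect obstruction theory with tangent class $\mathbb T+T_{\widetilde M/M}$. Its virtual class and localization formula \cite{GP} descend to $M$ by homotopy invariance. By Siebert's formula \cite{Si}, the virtual classes of $M$ and of its fixed loci depend only on the schemes and their tangent classes. \qed

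\medskip
\textsc{Proof of Proposition \ref{wall}:} Let $M_{n,\ell}$ parametrize pairs in $\mathfrak M_n$ with an $\ell$-dimensional subspace $W\subset V$ such that
\begin{enumerate}
\item[(a)] $W\cap V(G)=0$ for every finite length subsheaf $G\subset F$;
\item[(b)] $W\to V(G)$ is nonzero for every nonzero quotient $G$ of $\operatorname{coker}s$.
\end{enumerate}
Then $M_{n,0}$ is the Hilbert scheme and $M_{n,n}$ is the space of stable pairs.

These are GIT conditions relative to $\mathsf M_n$. A one-parameter subgroup with a limit in $\mathfrak M_n$ is a weighted filtration of $F$. Its steps are subsheaves as in (a) and kernels of quotients as in (b), and its Hilbert-Mumford weight is a sum over the steps. Fix a rational $0<\epsilon<1/n$. Then (a) and (b) express semistability for $(\det V)^\epsilon(\det W)^{-1}$.

Now consider flags $W'\subset W$ of dimensions $\ell-1$ and $\ell$, and put
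\[
\mathcal L_\theta=(\det V)^\epsilon(\det W')^{-1}(\det W)^{-\theta},\qquad \epsilon/2\le\theta\le1 .
\]
Semistability means that
\[
\dim(W'\cap V(G))+\theta\dim(W\cap V(G))\le\epsilon\operatorname{length}G
\]
for the subsheaves $G$, and that the reverse inequality holds for the images of $W'$ and $W$ in the quotients. For any $\theta$ it implies (a) for $W'$ and (b) for $W$. For $\theta=\epsilon/2$ it says that $W'$ satisfies both conditions. For $\theta=1$ it says that $W$ does.

Let $M$ be the master space \cite{Th} of this variation. It is the semistable locus of $\PP(\OO\oplus\det W)$ over the flag bundle, for the polarization restricting to $\mathcal L_{\epsilon/2}$ and $\mathcal L_1$ on the two sections. Off these sections it consists of the flags semistable for some $\theta$, with a trivialization of $\det W$.

An automorphism of $(F,s)$ has the form $1+\varphi$, with $\varphi:\operatorname{coker}s\to F$. If it preserves the flag, then $\varphi(W')=0$ by (a). If it also acts trivially on $\det W$, then $\varphi(W)\subset W'$. In that case $\varphi(W)=0$ by (a), and $\varphi=0$ by (b). Similarly, points of the two sections and of $M_{n,\ell}$ have no automorphisms. So $M$ and $M_{n,\ell}$ are schemes, projective over $\mathsf M_n$, and Lemma \ref{vir} applies to them.

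Let $(-1)^{\ell(n-\ell)}a_{n,\ell}\in H^*(B)\otimes\kk$ be the integral of $1$ over $[M_{n,\ell}]^{vir}$. Let $h_k$ be its integral over $[\Hilb^k(X/B)]^{vir}$.

The group $\CC^*$ acts on $M$ by scaling $\det W$. For a fixed component, let $\rho$ be the rank of the part of $\mathbb T$ of weight $+1$. There are three kinds of fixed loci.
\begin{enumerate}
\item The bundle $\PP(V/W')\to M_{n,\ell-1}$, with $\rho=1$.
\item The bundle $\PP(W^\vee)\to M_{n,\ell}$, with $\rho=-1$.
\item For $k\ge1$, the locus where $F=F'\oplus G$ with $G$ of length $k$, the section $s$ lies in $F'$, $W'\subset V(F')$, and $W=W'\oplus\CC w$ with $w\in V(G)$.
\end{enumerate}
In (3), condition (b) says that $w$ generates $G\otimes A$, and $(F',s,W')$ satisfies (a) and (b). Conversely, every such object is semistable for $\theta=k\epsilon$. So this locus is $M_{n-k,\ell-1}\times_B\Hilb^k(X/B)$, and the fixed part of $\mathbb T$ is the sum of the tangent classes of the factors. The summand $G$ has weight $-1$, so the part of weight $+1$ is
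\[
\chi(G,\OO)-\chi(G,F')+\operatorname{Hom}(\CC w,V(F')/W')-\kappa\otimes\operatorname{Hom}(W',V(G))^\vee .
\]
Thus $\rho=n-k-\ell+1-\ell k$.

On every fixed component the moving part has weights $\pm1$, and $\kappa\otimes\mathbb T^\vee=-\mathbb T$. If $z$ is the parameter of $\CC^*$, the inverse Euler class of the moving part is therefore
\[
(-1)^\rho\big(1-\rho t/z+O(z^{-2})\big).
\]
The pushforward of $[M]^{vir}$ to $\mathsf M_n$ is polynomial in $z$. Take the coefficient of $z^{-1}$ in its localization formula, and then integrate over $\mathsf M_n$ by $T$-localization. In (1) and (2), a fibre $\PP^{j-1}$ contributes $\int e(\kappa\otimes\Omega)=(-1)^{j-1}j$. After dividing by $t$ we obtain
\[
\ell\,a_{n,\ell}=\sum_{k\ge0}(n-k-\ell+1-\ell k)\,h_k\,a_{n-k,\ell-1},
\]
where the term $k=0$ comes from (1).

Put $H=\sum h_kq^k$ and $G_\ell=H^{-\ell-1}\sum_na_{n,\ell}q^{n-\ell}$. Up to the chosen order, the recursion says that $\ell G_\ell=dG_{\ell-1}/dq$. So the coefficient of $q^n$ in $G_0$ is $G_n(0)=a_{n,n}$. After the shift by $q^{A\cdot\beta}$, the series $G_0$ is the reduced DT series and $\sum a_{n,n}q^n$ is the PT series. \qed

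\section{The Degeneration Argument}

Let $\tau=\tau_{k_1}(\gamma_1)\cdots\tau_{k_r}(\gamma_r)$. Pandharipande and Pixton \cite{PP1,PP2} attach to $\tau$ a Gromov-Witten insertion
\[
\overline\tau=\sum_\pi\pm\prod_{I\in\pi}\sum_\alpha\tau_\alpha(\widetilde{\mathsf K}_{k_I,\alpha}\cdot\gamma_I),\qquad\widetilde{\mathsf K}_{k_I,\alpha}\in\CC[c_1,c_2,c_3]((u)).
\]
Here $\alpha$ is a nonempty partition, and $\tau_\alpha(\gamma)$ is $\prod\psi_i^{\alpha_i-1}$ times the evaluation pullback of the class $\gamma$ on the small diagonal. The signs come from permuting odd classes, and we use the same signs in \eqref{rule}. If all $k_a$ vanish then $\overline\tau=\tau$. In general $\overline\tau$ is a nonzero multiple of $\tau$, plus terms with smaller $\sum(k_a+1)$. Hence Proposition \ref{caps} remains true with barred monomials.

We attach three series to $\tau$ and $\beta$:
\begin{itemize}
\item $(-i)^{d_\beta}$ times the GW partition function with insertion $\overline\tau$;
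\item $(-q)^{-d_\beta/2}$ times the PT series with insertion $\tau$;
\item $(-q)^{-d_\beta/2}$ times the DT series with insertion \eqref{rule}.
\end{itemize}
We say that they \emph{match} if they are expansions of one rational function of $(-q)^{1/2}=e^{iu/2}$ with coefficients in $H^*(B)\otimes\kk$. We call a threefold or a family \emph{good} if they match for all $\tau$ and all $\beta$, including $\beta=0$. We will prove the following extension of Theorem \ref{main}.

\begin{thm}\label{desc}
Every threefold as in Theorem \ref{main} is good.
\end{thm}

The starting point is the toric case.

\begin{lem}\label{toric}
(i) A toric threefold which is projective or a local surface is good, provided $T$ acts through its big torus.

(ii) Let $T=\CC^*$. Let $Y\to(\PP^1)^d$, $d\ge0$, be a $GL_2\times T$-equivariant family whose fibres over $\{0,\infty\}^d$ are toric for the maximal torus. Then the twist of this family by a rank two bundle on $B$ is good. The series still match if we also insert a $GL_2$-equivariant class on the space of $T$-invariant $1$-cycles.
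\end{lem}

\textsc{Proof:} For the big torus, (i) follows from \cite[Theorem 7]{PP1} and Proposition \ref{psi}. The proof in \cite{PP1} matches the capped localization formulas term by term. So the contributions of each invariant cycle match.

The $T$-fixed loci are proper. Hence the coefficients of the series in (i) and (ii) lie in the local ring $\mathcal R$ of the Lie algebra of the big torus along that of $T$. This ring is regular, so by Fatou's lemma a rational series in $\mathcal R((q))$ has a denominator in $1+q\mathcal R[q]$. Matching is therefore preserved by restriction to $T$, and by Taylor expansion in the remaining parameters. This proves (i). For (ii), use the Leray-Hirsch theorem and the fact that $H^*_{GL_2}((\PP^1)^d)$ embeds in the equivariant cohomology of the fixed points. \qed

\medskip
Let $\mathcal W$ be an equivariant degeneration with smooth total space and special fibre $Y_1\cup_DY_2$. Write $Y_1\#Y_2$ for its general fibre, and suppose the $\gamma_a$ extend to $\mathcal W$. The degeneration formulas \cite{Li1,LW} express each of our series as a nondegenerate pairing of relative series of $(Y_1,D)$ and $(Y_2,D)$. One sums over the ways of dividing $\beta$ and the factors of $\tau$ between the two sides. These formulas are identities of virtual cycles, and we use them equivariantly and over $B$.

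In the relative theories the $c_i$ are Chern classes of the logarithmic tangent bundle, and small diagonals lie in the spaces of points on expansions. The compatibility of $\overline\tau$ with degeneration is treated in \cite[Section 1]{PP2} and \cite{Ob}. For \eqref{rule} it holds because each $\Psi_{k_I}(\gamma_I)$ is an integral over the expanded threefold, and so is the sum of the integrals over its two halves. We use two further kinds of insertion.

\begin{enumerate}
\item[(D1)] Suppose $\mathcal W$ is a bundle over a degenerating curve, with diagonal $\Delta$. Then $\tau_k\tau_l(\Delta\cdot\gamma\boxtimes\gamma')$, defined by K\"unneth decomposition, may be treated as a single factor. Indeed, on the space of pairs of points on expansions, $\Delta$ extends to the divisor where the two points lie over the same point of the expanded curve. Its restriction vanishes when they are on different sides. So this is a case of the formula for marked invariants in \cite{Ob}, which reads the same for ideal sheaves and for stable pairs.

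\item[(D2)] We may insert a class pulled back from the space of $1$-cycles in the fibres of $\mathcal W$. By the localization theorem, it is enough to give this class on the $T$-invariant cycles.
\end{enumerate}

The relative series take values in $\FF^\bullet=\bigoplus_d\FF_d^\bullet$, where $\bullet$ is GW, DT or PT. In the last two cases $\FF_d^\bullet$ is $H_T^*(\Hilb^dD)$ with scalars extended to $\kk((q^{1/2}))$. For the divisors $D$ below, the three spaces $\FF_d^\bullet$ are free over $H^*(B)$ by Leray-Hirsch, and have the same rank by G\"ottsche's formula.

We now fix a \emph{background}. It consists of factors $O_1,\dots,O_r$ to be inserted, and a monoid $\Gamma$ of effective classes in which we record the curves. Put
\[
\Lambda=H^*(B)\otimes\CC[\Gamma]\otimes\CC[\epsilon_1,\dots,\epsilon_r]/(\epsilon_1^2,\dots,\epsilon_r^2),
\]
where $\epsilon_a$ has the parity of $O_a$. We discard the classes in $\Gamma$ above an arbitrarily large degree, so that $\Lambda$ has a nilpotent maximal ideal $\mm$. We extend scalars in $\FF^\bullet$ to $\Lambda$, and always insert $\prod(1+\epsilon_aO_a)$.

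The pair $(Y_1,D)$ then gives a vector $a\in\FF^\bullet$. Only finitely many $d$ will occur in it. The pair $(Y_2,D)$ gives a functional $b$, and $\langle a,b\rangle$ is the series of $Y_1\#Y_2$. In defining $b$ we may add insertions supported away from $D$, and fix intersection numbers with divisors disjoint from $D$.

Let $P$ and $P'$ be the $\PP^1$-bundles over $D$ with $P\#Y_2=Y_2$ and $Y_1\#P'=Y_1$, which arise by degeneration to the normal cone of $D$. Each has a \emph{far} section disjoint from $D$, and inherits the background from $D$. Fix the degree $d\geq0$ on the far section and insert a monomial of classes supported there. This gives vectors $a_i$ from $P$ and functionals $b_j'$ from $P'$.

In our applications, either no curve in $D$ has class zero in $\Gamma$, or $D$ is an exceptional divisor and the curves of class zero are the contracted ones. These have negative degree on $N_{D/Y_1}$. Thus, modulo $\mm$, a vector $a_i$ of far degree $d$ lies in $\FF_{\le d}$, and a functional $b_j'$ of far degree $d$ vanishes on $\FF_{<d}$. In degree $d$ only the fibre class contributes to either. Proposition \ref{caps}, case (A) with $c=1$ or case (B), now shows that modulo $\mm$:
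\begin{itemize}
\item the $b_j'$ have no common kernel on $\FF^{GW}$;
\item the $a_i$ of far degree at most $d$ span $\FF^{GW}_{\le d}$.
\end{itemize}
We discard some of the $a_i$, so that the rest give a basis for every $d$.

\begin{lem}\label{transfer}
Let $b_j$ be functionals as above with no common kernel on $\FF^{GW}/\mm$. Suppose that all $\langle a_i,b_j\rangle$ and all $\langle a,b_j\rangle$ match. Then $a=\sum x_ia_i$ in all three theories, with matching coefficients $x_i$. Consequently $\langle a,b\rangle$ matches for every $b$ such that all $\langle a_i,b\rangle$ match.
\end{lem}

\textsc{Proof:} The matrix $(\langle a_i,b_j\rangle)$ has rational entries, common to the three theories. Its rows are independent modulo $\mm$, as one sees in GW theory. So the $a_i$ are independent modulo $\mm$ in the other two theories as well. By counting ranks in $\FF_{\le d}$ and applying Nakayama's lemma, they form a basis in each theory.

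Choose a finite set of indices $i$ which supports $a$ in all three theories. Choose equally many indices $j$ giving an invertible minor. In each theory the coordinates of $a$ are the unique solution of the same system $\sum_ix_i\langle a_i,b_j\rangle=\langle a,b_j\rangle$. \qed

\medskip
Since $P\#Y_2=Y_2$, the series $\langle a_i,b\rangle$ match whenever $Y_2$ is good.

\section{Bundles over Curves and Blow-ups}

A \emph{toric bundle} over a smooth projective curve $C$ is the bundle of smooth toric surfaces associated to two line bundles $L_1,L_2$ on $C$. We assume that the fibre is projective and $T$ acts through its torus, or that the total space is a local surface. The threefolds of \cite{GS} are examples.

\begin{prop}\label{bundle}
Every toric bundle over a curve is good.
\end{prop}

\begin{prop}\label{birat}
Let $X$ and $X'$ be smooth projective threefolds which are $T$-equivariantly birational. If $X$ is good, then so is $X'$.
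\end{prop}

\textsc{Proof of Proposition \ref{bundle}:} Let $g$ be the genus of $C$. By deformation invariance we may take each $L_i$ to be a power of $\OO(p)$, for one point $p\in C$. The ring $H_T^*(X)$ is generated over $H_T^*(\mathrm{pt})$ by $H^1(C)$, the fibre class, and the toric divisors.

Move $(C,p)$ in moduli. The monodromy fixes $\beta$ and the even generators, and acts on $H^1(C)$ through $Sp_{2g}(\mathbf Z)$. Each of the three series is therefore an $Sp_{2g}$-invariant multilinear form in the classes from $H^1(C)$ which occur in $\tau$. Such a form is determined by its values on invariant tensors. These are spanned by products of copies of $\Delta-p\otimes1-1\otimes p$. So it suffices to treat backgrounds whose factors are $\tau_k(\gamma)$ or as in (D1), with $\gamma,\gamma'$ even.

Degenerate $(C,p)$ to two smooth rational curves meeting in $g+1$ points. The even classes extend. The lattice $H_2(X,\mathbf Z)$ is dual to the lattice generated by the divisors above, so we may record curves by their classes in the total space of the degeneration.

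The components $Y_1$ and $Y_2$ are toric, and $P'$ is a disjoint union of toric threefolds. Our series are multiplicative in disjoint unions, so all three are good by Lemma \ref{toric}. Apply Lemma \ref{transfer} with $b_j=b_j'$, and with $b$ given by $Y_2$. \qed

\medskip
\textsc{Proof of Proposition \ref{birat}:} By equivariant weak factorization \cite{AKMW,AT}, $X$ and $X'$ are joined by blow-ups and blow-downs of smooth projective threefolds along smooth invariant centres. So it suffices to compare $X$ with its blow-up $\sigma:\widetilde X\to X$ along a fixed point or a connected invariant curve $Z$. Let $N$ be the normal bundle of $Z$, let $D$ be the exceptional divisor, and put $Q=\PP(N\oplus\OO)$. With $Y_1=\widetilde X$ we have
\[
Y_1\#Q=X,\qquad Y_1\#P'=\widetilde X,\qquad P'=\operatorname{Bl}_ZQ .
\]

We claim that $Q$ and $P'$ are good. If $Z$ is a point, they are toric. If $Z$ is a curve, then $N$ has an invariant line subbundle, and so deforms equivariantly to a sum of two line bundles. If $T$ acts trivially on $Z$, we obtain toric bundles over $Z$, to which Proposition \ref{bundle} applies. Otherwise $Z=\PP^1$ and we obtain toric threefolds.

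Take the background insertions to be pulled back from $X$, and record curves by their classes in $X$.

If $\widetilde X$ is good, apply Lemma \ref{transfer} with $b_j=b_j'$ and with $b$ given by $Q$. This shows that $X$ is good.

If $X$ is good, let the $b_j$ be given by $Q$ with insertions supported on $Z$. They have no common kernel modulo $\mm$, by Proposition \ref{caps}(A). Let $b$ be given by $P'$, with any degree on the far section and any insertions supported there. Lemma \ref{transfer} shows that $\langle a,b\rangle$ matches. This covers all series of $\widetilde X$. Indeed, $H_T^*(\widetilde X)$ is spanned by pullbacks and classes supported on $D$, and a class $\beta$ is determined by $\sigma_*\beta$ and $D\cdot\beta$. \qed

\section{Local Surfaces and $S\times\PP^1$}

In this section $T=\CC^*$, and $S$ is any smooth projective surface.

\begin{prop}\label{local}
Every local surface is good.
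\end{prop}

\begin{prop}\label{product}
The threefold $S\times\PP^1$, with $T$ acting on the second factor, is good.
\end{prop}

\textsc{Proof of Proposition \ref{local}:} We first show that every family $X=\Tot K_{\mathcal S/B}$ is good. We use induction on the number $r$ of insertions, for all families at once.

\emph{No insertions.} Pardon's theorem \cite[Theorem 1.7]{Pa} applies to any smooth family of threefolds, not necessarily proper, in which all curves have $c_1\ge0$. It states that the GW and PT series match when the integrand is a compactly supported cohomology class on the relative space of $1$-cycles.

In our case $c_1=0$, and the invariant cycles of class $\beta$ form a compact set. By the localization theorem, some compactly supported equivariant class $\omega$ on the space of cycles restricts on that set to a power $t^e$. The equivariant integrals of $\omega$ are $t^e$ times our invariants. They are determined by integrating $\omega$, times classes from the base, in the families
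\[
\Tot(K_{\mathcal S/B}\boxtimes\OO(1))\to B\times\PP^m,\qquad m\gg0 .
\]
So the GW and PT series match. Proposition \ref{wall} adds the DT series.

\emph{The inductive step.} Let $\tau_k(\gamma)$ be one of $r$ insertions. Take the other $r-1$ as the background, and record curves by their classes in $\mathcal S$. Pull the family back to $B'=\mathcal S$, where it acquires the diagonal section $p$. For $\xi\in H^*(B')$, the class $\xi\cdot[p]$ pushes forward to $\xi\cdot(t+K_{\mathcal S/B})$ on $X$. The second factor is invertible. By the projection formula, it therefore suffices to treat $\tau_k([p])$ over $B'$.

Degenerate the surfaces to the normal cone of $p$, and pull back the line bundle. Let $N$ be the normal bundle of $p$ in the family of surfaces. Then $Y_1$ is a family of local surfaces over the blow-up at $p$, and $Y_2$ is the twist by $N$ of $\PP^2\times\CC$. Let $b$ be given by $Y_2$ with the insertion $\tau_k([p])$. We must show that $\langle a,b\rangle$ matches.

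We construct the $b_j$ from other degenerations with the same $Y_1$. In the degenerating family of surfaces, blow up the strict transform of $p\times\mathbf A^1$, with exceptional divisor $E'$. Pass to the $d$-fold fibre power of $\PP(N)$ over $B'$, and blow up the $d$ tautological sections in turn on the strict transform of $E'$. Twist the line bundle by the relative canonical bundle of these blow-ups.

This does not change $Y_1$. The other component becomes the twist by $N$ of the cap (C). The general fibre is again the canonical bundle of a smooth family of projective surfaces.

Define $b_j$ by fixing the degree $d$ on the total transform of $E'$, fixing degrees $\nu_i$ on the $E_i$ with $\sum\nu_i=d$, multiplying by a class on the fibre power, and pushing forward to $B'$. The series $\langle a,b_j\rangle$ have fewer than $r$ insertions, so they match by induction. The series $\langle a_i,b_j\rangle$ and $\langle a_i,b\rangle$ match by Lemma \ref{toric}(ii).

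Modulo $\mm$, an effective class in the cap with these degrees has the form $(d+e)f+eE'-\sum\nu_iE_i$ with $e\ge0$. It meets $D$ in degree $d+e$. So $b_j$ vanishes on $\FF_{<d}$, and on $\FF_d$ it is a functional of type (C). By Proposition \ref{caps}, the $b_j$ for all $d$ have no common kernel. Lemma \ref{transfer} completes the induction.

\emph{Changing the line bundle.} Let $L$ be a line bundle on $S$, and let $H\subset S$ be a smooth connected curve. Degenerate $S$ to the normal cone of $H$, and let $\widetilde H$ be the strict transform of $H\times\mathbf A^1$. The line bundles $L$ and $L(\widetilde H)$ give degenerations
\[
\Tot L=Y_1\#R_0,\qquad\Tot L(H)=Y_1\#R_1
\]
with the same $Y_1$. Pull back the insertions from $S$, and record curves by their classes in $S$.

Both $R_0$ and $R_1$ are toric bundles over $H$, so they are good by Proposition \ref{bundle}. Both are caps of type (B), so either one supplies functionals $b_j$ for Lemma \ref{transfer}. Hence $\Tot L$ is good if and only if $\Tot L(H)$ is good. Every line bundle has the form $K_S(H_1-H_2)$ with $H_1$ and $H_2$ smooth and very ample, and the proposition follows. \qed

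\medskip
\textsc{Proof of Proposition \ref{product}:} We use induction on the degree $n$ of $\beta$ over $\PP^1$. For $n=0$, write each $\gamma_a$ as a sum of localized classes supported on $S\times0$ and $S\times\infty$. By localization, the series are then sums of products of series of two copies of $S\times\CC$. They match by Proposition \ref{local}.

Let $n>0$. An invariant cycle consists of curves in $S\times\{0,\infty\}$ and of $n$ fibres $y_1\times\PP^1,\dots,y_n\times\PP^1$. Consider the constant family with fibre $S\times\PP^1$ over $B=S$. On its invariant cycles we have the class $\eta$ pulled back from
\[
\sum_{i=1}^n[\{y_i=p\}]\in H^4(\operatorname{Sym}^nS\times B),
\]
where $p$ is the point of $B$. Since $\int_B\eta=n$, it suffices to show that the series of the family match when $\eta$ is inserted.

Degenerate the family to the normal cone of $Z=\Delta_S\times\PP^1$. The component $Y_2$ is $\PP(T_S\oplus\OO)\times\PP^1$. Pull back the background from $S\times\PP^1$, and record curves by their classes there. We extend $\eta$ using the strict transform of $\Delta_S\times\mathbf A^1$. The extension is additive in the cycle and vanishes for cycles in $Y_1$. By (D2), the series we want is $\langle a,b\rangle$, where $b$ is given by $Y_2$ with the insertion $\eta$.

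Let $J_m\subset\Lambda$ be the ideal generated by the classes of degree at least $m$ over $\PP^1$. Let the $b_j$ be given by $Y_2$ with insertions supported on $Z$. They have no common kernel modulo $\mm$, by Proposition \ref{caps}(A). By induction and the K\"unneth formula, the $\langle a,b_j\rangle$ match modulo $J_n$. The series $\langle a_i,b_j\rangle$ and $\langle a_i,b\rangle$ match by Lemma \ref{toric}(ii).

Lemma \ref{transfer}, applied over $\Lambda/J_n$, shows that the coordinates $x_i$ of $a$ match modulo $J_n$. The class $\eta$ vanishes on cycles without fibres, so $\langle a_i,b\rangle\in J_1$. Therefore
\[
\langle a,b\rangle=\sum_ix_i\langle a_i,b\rangle
\]
matches modulo $J_{n+1}$, as required. \qed

\medskip
\textsc{Proof of Theorems \ref{desc} and \ref{main}:} Suppose the torus acts nontrivially on $X$. Replacing it by its image in $\operatorname{Aut}X$ only changes the coefficients, so we may assume that the action is faithful. By Rosenlicht's theorem and Hilbert's Theorem 90, $X$ is equivariantly birational to $Y\times T$, with trivial action on $Y$.

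According as $T$ has rank $1$, $2$ or $3$, the threefold $X$ is thus equivariantly birational to $S\times\PP^1$, to $C\times\PP^2$, or to $\PP^3$. These are good by Proposition \ref{product}, Proposition \ref{bundle} and Lemma \ref{toric}. So $X$ is good by Proposition \ref{birat}.

For the trivial action, set $t=0$ in Proposition \ref{product} and apply Proposition \ref{birat} with the trivial torus. This proves Theorem \ref{desc}. Theorem \ref{main} is the case in which all $k_a$ vanish. \qed

\begin{rem}
Several of the methods above come from earlier work. Relative conditions were traded for descendents in \cite{MP,HLR}, and Proposition \ref{caps}(A) is a form of those results. Caps were inverted in two theories at once in \cite{MOOP,PP1,PP2}. The construction of $\Psi$ from $\Phi$ follows that of $\widetilde{\mathsf K}$ in \cite{PP1}. Blow-ups are related to tangency conditions in \cite{GPS,MS}. The monodromy argument is that of \cite{ABPZ,Ob}. The flag stability conditions in Section 3 go back to Mochizuki, see \cite{NY}, and Lemma \ref{vir} is a version of the symmetrized pullback of \cite{KLT}.
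\end{rem}

\begin{thebibliography}{99}

\bibitem{AKMW} D. Abramovich, K. Karu, K. Matsuki and J. W{\l}odarczyk, Torification and factorization of birational maps, \emph{J. Amer. Math. Soc.} 15 (2002).

\bibitem{AT} D. Abramovich and M. Temkin, Functorial factorization of birational maps for qe schemes in characteristic 0, \emph{Algebra Number Theory} 13 (2019).

\bibitem{ABPZ} H. Arg\"uz, P. Bousseau, R. Pandharipande and D. Zvonkine, Gromov-Witten theory of complete intersections via nodal invariants, \emph{J. Topol.} 16 (2023).

\bibitem{BP} J. Bryan and R. Pandharipande, The local Gromov-Witten theory of curves, \emph{J. Amer. Math. Soc.} 21 (2008).

\bibitem{ES} G. Ellingsrud and S. A. Str{\o}mme, Towards the Chow ring of the Hilbert scheme of $\PP^2$, \emph{J. Reine Angew. Math.} 441 (1993).

\bibitem{GS} A. Gholampour and Y. Song, Evidence for the Gromov-Witten/Donaldson-Thomas correspondence, arXiv:math/0510006.

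\bibitem{Go} L. G\"ottsche, The Betti numbers of the Hilbert scheme of points on a smooth projective surface, \emph{Math. Ann.} 286 (1990).

\bibitem{GP} T. Graber and R. Pandharipande, Localization of virtual classes, \emph{Invent. Math.} 135 (1999).

\bibitem{GPS} M. Gross, R. Pandharipande and B. Siebert, The tropical vertex, \emph{Duke Math. J.} 153 (2010).

\bibitem{HLR} J. Hu, T.-J. Li and Y. Ruan, Birational cobordism invariance of uniruled symplectic manifolds, \emph{Invent. Math.} 172 (2008).

\bibitem{KLT} N. Kuhn, H. Liu and F. Thimm, The 3-fold K-theoretic DT/PT vertex correspondence holds, arXiv:2311.15697.

\bibitem{LP} M. Levine and R. Pandharipande, Algebraic cobordism revisited, \emph{Invent. Math.} 176 (2009).

\bibitem{Li1} J. Li, A degeneration formula of GW-invariants, \emph{J. Differential Geom.} 60 (2002).

\bibitem{Li2} J. Li, Zero dimensional Donaldson-Thomas invariants of threefolds, \emph{Geom. Topol.} 10 (2006).

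\bibitem{LW} J. Li and B. Wu, Good degeneration of Quot-schemes and coherent systems, \emph{Comm. Anal. Geom.} 23 (2015).

\bibitem{MNOP} D. Maulik, N. Nekrasov, A. Okounkov and R. Pandharipande, Gromov-Witten theory and Donaldson-Thomas theory I, II, \emph{Compos. Math.} 142 (2006).

\bibitem{MOOP} D. Maulik, A. Oblomkov, A. Okounkov and R. Pandharipande, Gromov-Witten/Donaldson-Thomas correspondence for toric 3-folds, \emph{Invent. Math.} 186 (2011).

\bibitem{MP} D. Maulik and R. Pandharipande, A topological view of Gromov-Witten theory, \emph{Topology} 45 (2006).

\bibitem{MR} D. Maulik and D. Ranganathan, The GW/PT conjectures for toric pairs, arXiv:2603.07772.

\bibitem{MS} D. McDuff and K. Siegel, Counting curves with local tangency constraints, \emph{J. Topol.} 14 (2021).

\bibitem{NY} H. Nakajima and K. Yoshioka, Perverse coherent sheaves on blowup, III, \emph{Kyoto J. Math.} 51 (2011).

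\bibitem{Ob} G. Oberdieck, Marked relative invariants and GW/PT correspondences, arXiv:2112.11949.

\bibitem{OP} A. Okounkov and R. Pandharipande, The local Donaldson-Thomas theory of curves, \emph{Geom. Topol.} 14 (2010).

\bibitem{PP1} R. Pandharipande and A. Pixton, Gromov-Witten/Pairs descendent correspondence for toric 3-folds, \emph{Geom. Topol.} 18 (2014), arXiv:1203.0468.

\bibitem{PP2} R. Pandharipande and A. Pixton, Gromov-Witten/Pairs correspondence for the quintic 3-fold, \emph{J. Amer. Math. Soc.} 30 (2017), arXiv:1206.5490.

\bibitem{PT} R. Pandharipande and R. P. Thomas, Curve counting via stable pairs in the derived category, \emph{Invent. Math.} 178 (2009).

\bibitem{Pa} J. Pardon, Universally counting curves in Calabi-Yau threefolds, arXiv:2308.02948, version of August 2025.

\bibitem{STV} T. Sch\"urg, B. To\"en and G. Vezzosi, Derived algebraic geometry, determinants of perfect complexes, and applications to obstruction theories for maps and complexes, \emph{J. Reine Angew. Math.} 702 (2015).

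\bibitem{Si} B. Siebert, Virtual fundamental classes, global normal cones and Fulton's canonical classes, in \emph{Frobenius Manifolds}, Vieweg, 2004.

\bibitem{ST} J. Stoppa and R. P. Thomas, Hilbert schemes and stable pairs: GIT and derived category wall crossings, \emph{Bull. Soc. Math. France} 139 (2011).

\bibitem{Th} M. Thaddeus, Geometric invariant theory and flips, \emph{J. Amer. Math. Soc.} 9 (1996).

\end{thebibliography}

\end{document}
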